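\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Absolute continuity of the SRB measure for fat solenoidal attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real analytic skew products of the annulus that expand the base circle and contract the fibers. When area is expanded on average, we show that either the attractor is a single graph or the SRB measure is absolutely continuous. No genericity or transversality is assumed. In the second case the conditional measure on every stable leaf has a density in $L^p$ for some $p>1$, and correlations decay exponentially against bounded measurable observables. Without any condition on area, we prove the Kaplan--Yorke formula whenever the attractor is not a graph.
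\end{abstract}

\maketitle

\section{Introduction}

Since the work of Sinai, Ruelle and Bowen it is known that a uniformly hyperbolic attractor carries a measure, the SRB measure, describing the orbits of almost all nearby points. For a dissipative diffeomorphism this measure is singular. A non-invertible map, however, can contract one direction and still expand area. The attractor must then overlap itself, and one expects the SRB measure to have a density. The fat baker's transformations of Alexander and Yorke \cite{AY84} show that this can fail. Their SRB measures are built from Bernoulli convolutions, which are absolutely continuous for almost every contraction rate in $(1/2,1)$ \cite{So95} but singular at reciprocals of Pisot numbers \cite{Er39}.

Tsujii \cite{Ts01} introduced the smooth models
\begin{equation}\label{affine}
T(x,y)=(bx \bmod 1,\ \gamma y+\phi(x)),\qquad 1/b<\gamma<1,
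\end{equation}
called fat solenoidal attractors, and proved absolute continuity for $C^2$-generic $\phi$. His proof rests on a transversality condition, which limits the number of mutually tangent unstable curves. Conditions of this kind also give smoother densities and a spectral gap \cite{AGT06}, and apply to nonlinear maps \cite{Ra03,Ts05}. They are hard to check for a given map. Shen \cite{Sh18} obtained absolute continuity for all $b$ and $\gamma$ when $\phi$ is a sine function.

There is one evident obstruction: the attractor may be the graph of a function. For \eqref{affine} with $\phi$ real analytic, Ren \cite{Re24} proved that in every other case the SRB measure has dimension two. His work builds on \cite{RS21} and on Hochman's inverse theorem for entropy \cite{Ho14}. Recently Leclerc and Ren \cite{LR26} proved polynomial Fourier decay for real analytic skew products $(f(x),g(x,y))$, and recorded the following open question. \emph{If the attractor is not a single graph and $|f'\,\partial_yg|>1$ everywhere, must the SRB measure be absolutely continuous?}

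In this paper we show that the answer is yes. Expansion of area is needed only on average, and the conclusion holds on every stable leaf. We also extend Ren's dimension formula to nonlinear maps.

Our use of leaf averages in Sections \ref{s.every} and \ref{s.decay} follows Castro and Nascimento \cite{CN17}. To study solenoid-like diffeomorphisms, they distribute mass over the inverse branches on each stable leaf. This gives a holonomy invariant family of probabilities. They then control the transfer operator through leaf averages and a comparison between neighboring leaves. In their setting the pieces of a leaf are disjoint. Here the pieces overlap, and the leaf measures are those that appear in \cite{Ts01}. Invariance under holonomy lets us freeze a set of pasts and integrate across the leaves, which is where all our cancellations come from. The comparison between leaves then turns a statement about almost every leaf into one about every leaf, and yields the decay of correlations.

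What replaces transversality is the following fact: \emph{almost surely, a point together with the slope of its unstable curve determines the whole past}. To prove it, we show that the higher derivatives of the unstable curves take values in very thin sets. Curves running in a thin set cannot cross at typical points. This principle, and the functions used to prove it, come from the work of Alberti, Cs\"ornyei and Preiss on null sets \cite{ACP05}; see also \cite{Al93}. It follows that typical tangencies have subexponential multiplicity. An $L^2$ estimate in the spirit of \cite{Ts01,AGT06} can then be iterated over finitely many values of the dimension.

The method has a cost. Our exponents are not effective, whereas transversality gives square integrable densities. We also do not decide absolute continuity when area is exactly preserved on average.

Section \ref{s.context} contains the statements and some examples. The leaf measures are built in Section \ref{s.leaf}. Analyticity is used only in Section \ref{s.analytic}. Sections \ref{s.jet} and \ref{s.count} deal with tangencies. We prove absolute continuity and the dimension formula in Section \ref{s.ac}, pass to every leaf in Section \ref{s.every}, and treat correlations in Section \ref{s.decay}.

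\section{Context and statement of the main results}\label{s.context}

Let $\T=\R/\Z$, let $J$ be a compact interval and put $M=\T\times J$. We consider $C^\infty$ maps
\[
T:M\to\operatorname{int}M,\qquad T(x,y)=(f(x),g(x,y)),
\]
such that, at every point,
\begin{itemize}
\item[(H1)] $|f'|>1$;
\item[(H2)] $0<|\partial_yg|<1$.
\end{itemize}
We call $T$ \emph{analytic} if it is real analytic in a neighborhood of $M$. The attractor is $\Lambda=\bigcap_{n\ge0}T^n(M)$, and the stable leaves are the segments $\{x\}\times J$.

The map $f$ has a unique absolutely continuous invariant probability, whose density is smooth and positive. The \emph{SRB measure} $\mu$ is the only $T$-invariant probability that projects onto it. Its conditional measures on stable leaves have a unique weakly continuous version, which we denote by $(m_x)_{x\in\T}$. Set
\[
\chi_u=\int\log|f'|\,d\mu,\qquad \chi_s=-\int\log|\partial_yg|\,d\mu .
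\]
Both numbers are positive, and $\chi_u-\chi_s=\int\log|\det DT|\,d\mu$.

Each backward $f$-orbit of a point $x$ determines an \emph{unstable curve}, the graph of a smooth function defined near $x$; see \eqref{defS}. Our nondegeneracy condition is the following.
\begin{itemize}
\item[(N)] For every $x$, distinct backward orbits of $x$ give functions with distinct Taylor series at $x$.
\end{itemize}

\subsection{Statement of the main results}

\begin{maintheorem}[Absolute Continuity]\label{A}
Assume \textup{(N)} and $\chi_u>\chi_s$. There are $p>1$ and $C,\delta>0$ such that every $m_x$ has a density $h_x$, and
\[
\|h_x\|_{L^p}\le C,\qquad \|h_x(\cdot+t)-h_{x'}\|_{L^1}\le C(|t|+|x-x'|)^\delta
\]
for all $x,x'\in\T$ and $t\in\R$. In particular, $\mu$ is absolutely continuous with density in $L^p(M)$.
\end{maintheorem}

\begin{maintheorem}[Analytic Dichotomy]\label{B}
If $T$ is analytic, then either $\Lambda$ is the graph of an analytic function $\T\to J$, or \textup{(N)} holds.
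\end{maintheorem}

A graph has zero area, so these two theorems answer the question above.

\begin{corollary}\label{main}
Let $T$ be analytic with $\chi_u>\chi_s$, for instance with $|f'\,\partial_yg|>1$ everywhere. Then $\mu$ is absolutely continuous if and only if $\Lambda$ is not a graph.
\end{corollary}

The proof also gives the dimension of $\mu$, whatever the sign of $\chi_u-\chi_s$.

\begin{maintheorem}[Kaplan--Yorke Formula]\label{C}
Assume \textup{(N)}. For $\mu$-almost every $z$,
\[
\lim_{r\to0}\frac{\log\mu(B(z,r))}{\log r}=1+\min\Big\{1,\frac{\chi_u}{\chi_s}\Big\}.
\]
\end{maintheorem}

Finally, although $T$ contracts the leaves, no regularity is needed on the observable that is composed with the dynamics.

\begin{maintheorem}[Exponential Decay of Correlations]\label{D}
Assume \textup{(N)} and $\chi_u>\chi_s$. For every $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
\Big|\int(\varphi\circ T^n)\,\phi\,d\mu-\int\varphi\,d\mu\int\phi\,d\mu\Big|\le Ce^{-cn}\|\varphi\|_\infty\|\phi\|_{C^\alpha}
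\]
for all bounded measurable $\varphi$, all $\phi\in C^\alpha(M)$ and all $n\ge0$.
\end{maintheorem}

\subsection{Some Examples}

\begin{example}
For the maps \eqref{affine}, $\Lambda$ is a graph exactly when $\phi(x)=u(bx)-\gamma u(x)$ for a continuous $u$. This is impossible if $\phi$ is a nonconstant trigonometric polynomial of degree less than $b$. Indeed, $k\ne0$ and $\hat\phi(k)\ne0$ would give $\hat u(kb^j)=-\gamma^{-j-1}\hat\phi(k)$, which is unbounded in $j$. Let $\om_1,\om_2,\dots$ be independent and uniform in $\{0,\dots,b-1\}$. By Theorems \ref{A} and \ref{B}, the random series
\[
\sum_{n\ge1}\gamma^{n-1}\phi\Big(\frac{x+\om_1+b\om_2+\dots+b^{n-1}\om_n}{b^n}\Big)
\]
has a density for \emph{every} $x$ and \emph{every} $\gamma\in(1/b,1)$.
\end{example}

\begin{example}
Let $f$ be any analytic circle map with $f'\ge16$, and let $g(x,y)=\frac14\sin y+\sin2\pi x$ on $J=[-1.3,1.3]$. Then $|f'\,\partial_yg|>1$. Every point has one $f$-preimage where $\sin2\pi x>\frac12$ and another where $\sin 2\pi x<-\frac12$. The leaves over these two preimages have disjoint images, so $\Lambda$ is not a graph and Corollary \ref{main} applies.
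\end{example}

\section{Construction of the Leaf Measures}\label{s.leaf}

Replacing $T$ by $T^2$ and rotating the circle, we may assume that $f'>1$ and $f(0)=0$. Except in Section \ref{s.analytic}, we also change the coordinate $x$ smoothly so that $f$ preserves Lebesgue measure. The inequality $f'>1$ then holds automatically. These operations affect neither (N) nor the statements to be proved.

Fix $\theta<1$ bounding both $1/f'$ and $|\partial_yg|$. The letters $C,c$ denote positive constants that may change from line to line. The norm $\|\cdot\|$ of a measure is its total variation.

\subsection{Unstable curves}
Let $b$ be the degree of $f$, and let $F$ be the lift with $F(0)=0$. Put $\tau_i(x)=F^{-1}(x+i)$ for $0\le i<b$. Let $\Sigma=\{0,\dots,b-1\}^{\mathbb N}$, with shift $\sigma$. We write $\om|n=\om_1\dots\om_n$, and $[w]$ for the cylinder of a word $w$. For $w=\om|n$ and $x\in\R$ define
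\[
\tau_w=\tau_{\om_n}\circ\dots\circ\tau_{\om_1},\qquad x_n=\tau_w(x),\qquad I_w=\tau_w[0,1],
\]
\[
G_w(x,\cdot)=g(x_1,\cdot)\circ\dots\circ g(x_n,\cdot).
\]
For fixed $n$ the intervals $I_w$ tile $[0,1]$. For fixed $x$, the sequences $\om$ parametrize the backward orbits of $x$ bijectively. The unstable curves are the graphs of
\begin{equation}\label{defS}
S_\om(x)=\lim_{n\to\infty}G_{\om|n}(x,y),
\end{equation}
where the limit does not depend on $y\in J$. Their union is $\Lambda$, and
\begin{equation}\label{selfS}
S_\om(x)=G_{\om|n}\big(x,S_{\sigma^n\om}(x_n)\big).
\end{equation}
We measure how far two curves are from being tangent at $x$ by
\[
d_x(\om,\om')=|S_\om(x)-S_{\om'}(x)|+|S'_\om(x)-S'_{\om'}(x)|.
\]

\begin{lemma}\label{basic}
The following hold uniformly for $x\in[-1,2]$, $y,y'\in J$ and all words $w$.
\begin{enumerate}
\item $\tau_w'(x)\asymp|I_w|$ and $|\tau_w^{(k)}(x)|\le C_k|I_w|$ for $k\ge1$. Moreover $|\partial_yG_w(x,y)|\asymp|\partial_yG_w(x,y')|$ and $|\partial_y^2G_w|\le C|\partial_yG_w|$.
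\item Each derivative $S_\om^{(k)}(x)$ is bounded and jointly continuous in $(x,\om)$.
\item If $\om|n=\om'|n=w$ and $\Delta=S_\om-S_{\om'}$, then for $k\ge1$
\[
|\Delta^{(k)}(x)|\le C_k|\Delta(x)|+C_k\theta^n|I_w|.
\]
\item There is $C_0\ge1$ such that $\om_1=\om_1'$ implies $d_{x_1}(\sigma\om,\sigma\om')\le C_0\,d_x(\om,\om')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is the usual bounded distortion for compositions of contractions.

For (2), note that the $k$-th derivative of $g(\tau_i,u\circ\tau_i)$ is $\partial_yg\cdot(\tau_i')^k\,u^{(k)}\circ\tau_i$ plus terms involving only lower derivatives of $u$. By induction on $k$, the functions $G_w(\cdot,y)$ are bounded in every $C^k(\R)$. The convergence in \eqref{defS} is uniform, so by interpolation it holds in every $C^k$, uniformly in $\om$.

For (3), put $\tilde\Delta=S_{\sigma^n\om}-S_{\sigma^n\om'}$. By \eqref{selfS},
\[
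\Delta=A\cdot\tilde\Delta\circ\tau_w,\qquad A(x)=\prod_{j=1}^nA_j(x_j),
\]
where
\[
A_j(t)=\int_0^1\partial_yg\big(t,\,sS_{\sigma^j\om}(t)+(1-s)S_{\sigma^j\om'}(t)\big)\,ds .
\]
We have $c\le|A_j|\le\theta$, and the $A_j$ are bounded in every $C^k$. By (1), the derivatives of $x\mapsto x_j$ are $O(\theta^j)$. Hence the derivatives of $\log|A|$ are bounded, and $|A^{(k)}|\le C_k|A|\le C_k\theta^n$.

Now apply Leibniz's rule. The term in which all derivatives fall on $A$ is at most $C_k|\Delta|$. Every other term contains a derivative of $\tilde\Delta\circ\tau_w$, and so is $O(\theta^n|I_w|)$. This proves (3).

Item (4) follows from the same factorization with $n=1$.
\end{proof}

\subsection{Mass distribution}
Since $f$ preserves Lebesgue measure, $\sum_i\tau_i'=1$. So there are probabilities $P_x$ on $\Sigma$ with $P_x[w]=\tau_w'(x)$, and
\begin{equation}\label{markov}
P_x\big([w]\cap\sigma^{-n}E\big)=\tau_w'(x)\,P_{\tau_wx}(E)\qquad(|w|=n).
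\end{equation}
For linear $f$ this is the equidistributed mass $b^{-n}$ of \cite{CN17}, and it does not depend on $x$. In general $P_x=\rho(x,\cdot)P_0$, where
\[
\rho(x,\om)=\lim_n\tau'_{\om|n}(x)/\tau'_{\om|n}(0).
\]
By Lemma \ref{basic}(1), for $x\in[-1,2]$ the function $\rho$ is bounded away from zero, and it is bounded together with all its $x$-derivatives.

Let $m_x$ be the image of $P_x$ under $\om\mapsto S_\om(x)$. It is $1$-periodic in $x$. If $\mathcal W$ is a finite set of words whose cylinders partition $\Sigma$, then \eqref{selfS} and \eqref{markov} give
\begin{equation}\label{selfm}
m_x=\sum_{w\in\mathcal W}\tau_w'(x)\,G_w(x,\cdot)_*m_{\tau_wx}.
\end{equation}
Differentiating $\int\varphi(S_\om(x))\rho(x,\om)\,dP_0$ in $x$, we get the comparison between leaves:
\begin{equation}\label{holo}
|m_x(\varphi)-m_{x'}(\varphi)|\le C|x-x'|\,\|\varphi\|_{C^1(J)}.
\end{equation}
By \eqref{selfm}, the measure $\int_0^1\delta_x\times m_x\,dx$ is $T$-invariant, so it equals $\mu$. By \eqref{holo}, the $m_x$ are the conditional measures of Section \ref{s.context}.

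On the compact space $X=[0,1]\times\Sigma$ consider
\[
d\PP=dx\,dP_x(\om),\qquad R(x,\om)=(\tau_{\om_1}x,\sigma\om),\qquad \Pi(x,\om)=(x,S_\om(x)).
\]
Then $R$ preserves $\PP$, $\Pi_*\PP=\mu$, and $T\circ\Pi\circ R=\Pi$.

We need two classical facts about expanding maps. First, $(R,\PP)$ is ergodic, being coded continuously by a full two-sided shift with a Gibbs measure. Large deviation bounds therefore hold \cite{Ki90,Yo90}: for continuous $\Phi:X\to\R$ and $\ep>0$ there are $C,c>0$ with
\begin{equation}\label{LD}
\PP\Big\{\Big|\frac1n\sum_{j<n}\Phi\circ R^j-\int\Phi\,d\PP\Big|>\ep\Big\}\le Ce^{-cn}.
\end{equation}
Second, the transfer operator $\mathcal L\varphi=\sum_i\tau_i'\,\varphi\circ\tau_i$ contracts a cone of Lipschitz functions in the projective metric \cite{Li95}, and so
\begin{equation}\label{cone}
\Big\|\mathcal L^n\varphi-\int_0^1\varphi\,dx\Big\|_\infty\le Ce^{-cn}\|\varphi\|_{\rm Lip}.
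\end{equation}

\section{The Analytic Dichotomy}\label{s.analytic}

For the affine maps \eqref{affine}, a dichotomy of this kind was proved by Ren and Shen \cite{RS21}. The argument below works in the nonlinear case.

\begin{proof}[Proof of Theorem \ref{B}]
By (H1) and (H2), the maps $\tau_i$ preserve a thin complex strip around $\R$. For $x$ in a sufficiently thin strip, $g(x,\cdot)$ preserves a fixed complex neighborhood of $J$. So the functions $G_w(\cdot,y)$ are holomorphic and uniformly bounded on a strip, and each $S_\om$ is analytic on $\R$. Suppose that (N) fails. Then $S_\om\equiv S_{\om'}$ for some $\om\ne\om'$. We show that all the $S_\om$ coincide.

Identify $\om$ with $\sum_n\om_nb^{n-1}$ in the ring $\Z_b$ of $b$-adic integers. Since $x_n=F^{-n}(x+\om_1+\dots+b^{n-1}\om_n)$, we have
\[
S_\om(x+1)=S_{\om+1}(x),\qquad S_{b\om}(F(x))=g(x,S_\om(x)).
\]
Let $\iota$ be the increasing homeomorphism of $\R$ with $\iota(x+1)=\iota(x)+1$ and $F(\iota(x))=\iota(bx)$. Then $S(x,\om)=S_\om(\iota(x))$ defines a continuous function on the solenoid
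\[
\mathbb S=(\R\times\Z_b)/\{(k,-k):k\in\Z\}.
\]
This is a compact connected group with dual $\Z[1/b]$, and multiplication by $b$ is an automorphism of it. The projection $\pi:\mathbb S\to\T$ has kernel $\Z_b$, and
\begin{equation}\label{sol}
S(bz)=g\big(\iota(\pi z),S(z)\big).
\end{equation}
Put $h=\om'-\om\in\Z_b\setminus\{0\}$. The line $\R\times\{\om\}$ is dense in $\mathbb S$, so $S(z+h)=S(z)$ for all $z$.

For $d\in\Z_b$ consider the closed set
\[
Y_d=\{z\in\mathbb S:S(z+d)=S(z)\}.
\]
It is invariant under translation by $\pm h$. The maps $g(x,\cdot)$ are injective and $\pi(z+d)=\pi z$, so \eqref{sol} gives $bY_d=Y_{bd}$. Hence $Y_1=b^{-n}Y_{b^n}$ is invariant under translation by $\pm b^{-n}h$ for every $n\ge0$.

These elements generate a dense subgroup of $\mathbb S$. Otherwise a nontrivial character would vanish on all of them, and a multiple of it would have the form $k\pi$ with $k\in\Z\setminus\{0\}$. This would mean $kh\in b^n\Z_b$ for all $n$, that is, $kh=0$. But $\Z_b$ has no torsion.

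So $Y_1$ is empty or equal to $\mathbb S$. The function $S(z+1)-S(z)$ is continuous and has zero Haar integral on the connected group $\mathbb S$, so it has a zero. Thus $Y_1=\mathbb S$. Since $\Z$ is dense in $\Z_b$, the function $S_\om$ does not depend on $\om$. It is periodic and analytic, and $\Lambda$ is its graph.
\end{proof}

\section{The Tangent Line Determines the Past}\label{s.jet}

We assume (N) from now on. The first lemma is a version of the width functions of \cite{ACP05}. Points of $\R^3$ are written $(z,v)\in\R^2\times\R$.

\begin{lemma}\label{width}
Let $K\subset\R^3$ be compact and let $L>0$. Suppose that for every $\ep>0$ the set $K$ is covered by finitely many slabs $\{|v-\ell_i(z)|\le t_i\}$, where the $\ell_i:\R^2\to\R$ are $L$-Lipschitz, $t_i>0$ and $\sum t_i<\ep$. Then there are smooth functions $W_n:\R^3\to\R$ such that
\[
W_n\to0\text{ uniformly},\qquad|\nabla W_n|\le L+1,\qquad\partial_vW_n=1\text{ on }K.
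\]
\end{lemma}

\begin{proof}
Double each slab and cover it by slabs of thickness $t=\min t_i$. This covers a neighborhood of $K$ by $N$ slabs $\{\ell_i\le v\le\ell_i+t\}$, with new $L$-Lipschitz functions $\ell_i$ and $Nt\le5\ep$. Sorting the values $\ell_i(z)$ at each $z$ changes neither the union nor the Lipschitz bound. So we may assume $\ell_1\le\dots\le\ell_N$.

Put $\tilde\ell_1=\ell_1$ and $\tilde\ell_{i+1}=\max\{\ell_{i+1},\tilde\ell_i+t\}$. These functions are $L$-Lipschitz, and the slabs $\{\tilde\ell_i\le v\le\tilde\ell_i+t\}$ have disjoint interiors. By induction on $i$,
\[
[\ell_i,\tilde\ell_i+t]\subset\bigcup_{j\le i}[\tilde\ell_j,\tilde\ell_j+t]
\]
at each $z$. Hence the union $O$ of the new slabs is a neighborhood of $K$. The Lipschitz function
\[
W(z,v)=\sum_i\min\{t,(v-\tilde\ell_i(z))^+\}
\]
satisfies $0\le W\le5\ep$. Almost everywhere, $\partial_vW=1_O$ and $|\nabla_zW|\le L$. Mollify $W$ at a scale smaller than the distance from $K$ to the complement of $O$, and let $\ep\to0$.
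\end{proof}

\begin{proposition}\label{jet}
The map $Z(x,\om)=(x,S_\om(x),S_\om'(x))$ is injective on a Borel subset of $X$ of full $\PP$-measure.
\end{proposition}

\begin{proof}
Fix $k\ge1$. Put $\Gamma(x,\om)=(x,S_\om(x),S_\om^{(k)}(x))$ and $K=\Gamma(X)$. For a word $w$ of length $n$, let $K_w=\Gamma([0,1]\times[w])$.

To compare two points of $K_w$, first move along one curve until the $x$-coordinates agree, and then use Lemma \ref{basic}(3). This gives, for $(z,v),(z',v')\in K_w$,
\[
|v-v'|\le L|z-z'|+t_w,\qquad t_w=C_k\theta^n|I_w|,
\]
with $L$ independent of $w$. The function
\[
\ell_w(z)=\inf_{(z',v')\in K_w}\big(v'+L|z-z'|\big)
\]
is $L$-Lipschitz, and $|v-\ell_w(z)|\le t_w$ on $K_w$. Since $\sum_{|w|=n}t_w=C_k\theta^n\to0$, Lemma \ref{width} applies to $K$.

The fields $\nabla W_n$ are bounded. Along a subsequence they converge weakly in $L^2(\Gamma_*\PP)$ to a Borel field $V=(V_1,V_2,1)$. Consequently,
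\[
\frac d{dx}W_n(\Gamma(x,\om))=\nabla W_n(\Gamma)\cdot\big(1,S_\om',S_\om^{(k+1)}\big)
\]
converges weakly in $L^2(\PP)$ to $V(\Gamma)\cdot(1,S'_\om,S_\om^{(k+1)})$.

Test this sequence against $\zeta(x)1_{[w]}(\om)/\rho(x,\om)$, with $\zeta\in C_c^1(0,1)$. Since $d\PP=\rho\,dx\,dP_0$, an integration by parts in $x$ gives
\[
-\iint W_n(\Gamma)\,\zeta'(x)1_{[w]}(\om)\,dx\,dP_0\longrightarrow0 .
\]
These test functions span a dense subspace of $L^2(\PP)$, so the weak limit vanishes:
\[
S_\om^{(k+1)}(x)=-V_1(\Gamma(x,\om))-V_2(\Gamma(x,\om))\,S'_\om(x)\qquad\PP\text{-a.e.}
\]
By induction on $k$, on one Borel set of full measure every derivative $S_\om^{(k)}(x)$ is a function of $Z(x,\om)$. Two points of this set with the same $Z$ have the same $x$ and the same Taylor series. By (N) they are equal.
\end{proof}

\section{Counting Tangencies}\label{s.count}

We now make Proposition \ref{jet} quantitative. Recall the constant $C_0$ of Lemma \ref{basic}(4).

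\begin{lemma}\label{count}
For every $\ep>0$ there are $c,\delta_0>0$ and Borel sets $E_n\subset X$ such that, for all large $n$, we have $\PP(X\setminus E_n)\le e^{-cn}$ and the following hold.
\begin{enumerate}
\item If $(x,\om)\in E_n$ and $w=\om|n$, then
\[
\tau_w'(x)\le e^{-(\chi_u-\ep)n},\qquad\min_{y\in J}|\partial_yG_w(x,y)|\ge e^{-(\chi_s+\ep)n}.
\]
\item If $\{x\}\times\mathcal A\subset E_n$ and $\mathcal A$ has $d_x$-diameter at most $\delta_0C_0^{-n}$, then $\mathcal A$ meets at most $e^{\ep n}$ cylinders of length $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1), the logarithms of the two quantities in (1) are, up to a bounded error, Birkhoff sums for $R$ of continuous functions. Their means are $-\chi_u$ and $-\chi_s$. So \eqref{LD} gives (1) outside an exponentially small set.

For (2), choose $\ep'>0$ so small that $\sum_{j\le2\ep'n}\binom njb^j\le e^{\ep n}$ for all $n$. By Proposition \ref{jet}, $Z$ is injective on a compact set $K\subset X$ with $\PP(K)>1-\ep'$. By compactness and the continuity of $Z$, there are an open set $O\supset K$ and $\delta_0>0$ such that
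\begin{equation}\label{sep}
(x,\om),(x,\om')\in O\ \text{ and }\ d_x(\om,\om')\le\delta_0\quad\Longrightarrow\quad\om_1=\om_1'.
\end{equation}
Call $j\in\{0,\dots,n-1\}$ a \emph{bad time} of $(x,\om)$ if $R^j(x,\om)\notin O$. Apply \eqref{LD} to a continuous function lying between $1_K$ and $1_O$. Outside an exponentially small set, there are at most $2\ep'n$ bad times. Let $E_n$ be the set where both this and (1) hold.

Let $\om,\om'\in\mathcal A$ have the same bad times, and suppose that $\om_{j+1}=\om'_{j+1}$ at each bad time $j$. We claim that $\om|n=\om'|n$. Assume that $\om|j=\om'|j$ for some $j<n$. By Lemma \ref{basic}(4),
\[
d_{x_j}(\sigma^j\om,\sigma^j\om')\le C_0^j\,d_x(\om,\om')\le\delta_0.
\]
Then $\om_{j+1}=\om'_{j+1}$, by assumption if $j$ is bad and by \eqref{sep} otherwise. This proves the claim.

So the word $\om|n$ is determined by the bad times and the corresponding letters. There are at most $e^{\ep n}$ choices for these.
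\end{proof}

\section{Absolute Continuity and Dimension}\label{s.ac}

All convolutions below are in the variable $y$, and all $L^p$ norms of functions of $(x,y)$ are taken on $[0,1]\times\R$. For a kernel $\kappa$ we write $\kappa_r=r^{-1}\kappa(\cdot/r)$. Fix a real even Schwartz function $\kappa$ with $\hat\kappa=1$ on $[-1,1]$ and $\hat\kappa=0$ outside $[-2,2]$. Put $\psi=\kappa-\kappa_2$. Then $\psi_r=\kappa_r-\kappa_{2r}$, and $\hat\psi$ is supported in $\{1/2\le|\xi|\le2\}$.

For Theorem \ref{D} we allow weights. Let $q:[-1,2]\times\Sigma\to\R$ be measurable and smooth in $x$. Set
\[
|q|_k=\sup_\om\|q(\cdot,\om)\|_{C^k},\qquad\mu^q=\Pi_*(q\PP),
\]
and let $m_x^q$ be the image of $q(x,\cdot)P_x$ under $\om\mapsto S_\om(x)$.

We say that $(\mathrm D_\beta)$ holds if, for some $c>0$ and all small $r$,
\[
\mu\big\{(x,y):m_x[y-r,y+r]>r^\beta\big\}\le r^c .
\]
Clearly $(\mathrm D_0)$ holds. Fix $a>0$ with $a(1+\chi_u+\chi_s+\log C_0)\le1/4$, and put
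\[
\beta_0=\min\{1,\chi_u/\chi_s\},\qquad\eta(\beta)=\tfrac a2(\chi_u-\beta\chi_s).
\]
Note that $0<\eta(\beta)\le1/8$ for $0\le\beta<\beta_0$.

\begin{proposition}\label{smooth}
Let $0\le\beta<\beta_0$ and assume $(\mathrm D_\beta)$. There are $k\ge1$ and $c,r_0>0$ such that, whenever $|q|_k\le1$ and $r<r_0$,
\[
\psi_r*\mu^q=u_r+v_r,\qquad\|u_r\|_2^2\le r^{\beta+\eta(\beta)-1},\qquad\|v_r\|_1\le r^c.
\]
\end{proposition}

\begin{proof}
Write $\eta=\eta(\beta)$ and $\ep=\eta/10$. Let
\[
n=\lfloor a\log(1/r)\rfloor,\qquad s=2r^{1-2\ep}e^{(\chi_s+\ep)n}.
\]
For small $r$ we have $s\le r^{1/2}$ and $C_0^{-n}\ge r^{1/4}$.

\emph{Step 1: the mass of nearly tangent curves.}
Let $E$ be the set of $(x,\om)\in E_n$ such that the interval of radius $s$ around $S_{\sigma^n\om}(x_n)$ has $m_{x_n}$-measure at most $s^\beta$. Lemma \ref{count}, $(\mathrm D_\beta)$ and the invariance of $\PP$ give $\PP(X\setminus E)\le r^c$. For $x\in[0,1]$ and $y,p\in\R$ consider
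\[
\mathcal A=\big\{\om:(x,\om)\in E,\ |S_\om(x)-y|\le r^{1-2\ep},\ |S_\om'(x)-p|\le r^{1/2-\ep}\big\}.
\]
Its $d_x$-diameter is at most $4r^{1/2-\ep}\le\delta_0C_0^{-n}$. So it meets at most $e^{\ep n}$ cylinders $[w]$ of length $n$.

Fix one of them. By \eqref{selfS} and Lemma \ref{count}(1), the points $S_{\sigma^n\om}(\tau_wx)$ with $\om\in\mathcal A\cap[w]$ are within $s$ of each other. By the definition of $E$, they lie in an interval of $m_{\tau_wx}$-measure at most $s^\beta$. Thus \eqref{markov} gives $P_x(\mathcal A\cap[w])\le\tau_w'(x)s^\beta$. Summing over $w$,
\begin{equation}\label{tang}
P_x(\mathcal A)\le2r^{\beta-2\ep}e^{-(\chi_u-\beta\chi_s-3\ep)n}\le Cr^{\beta+2\eta-3\ep}\le r^{\beta+3\eta/2}.
\end{equation}

\emph{Step 2: freezing the set of pasts.}
Divide $[0,1]$ into $\lceil r^{-1/2}\rceil$ equal intervals $U$. In each one choose a point $x_U$ such that the set $A_U=\{\om:(x_U,\om)\in E\}$ satisfies
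\[
|U|\,P_{x_U}(\Sigma\setminus A_U)\le\PP\big((U\times\Sigma)\setminus E\big).
\]
Define
\[
u_U(x,y)=\int_{A_U}\psi_r(y-S_\om(x))\,q(x,\om)\rho(x,\om)\,dP_0(\om).
\]
Let $u_r=u_U$ on $U\times\R$, and let $v_r=\psi_r*\mu^q-u_r$. Since $P_x\le CP_{x_U}$, we get $\|v_r\|_1\le C\,\PP(X\setminus E)$. This is the required bound, after decreasing $c$.

\emph{Step 3: integration across the leaves.}
Let $\zeta_U\ge0$ be a smooth function equal to $1$ on $U$, supported in the tripled interval $3U$, with $|\zeta_U^{(j)}|\le C_jr^{-j/2}$. Put $\Psi=\psi*\psi$. Then
\[
\int_U\int_\R u_r^2\,dy\,dx\le\int\zeta_U\int_\R u_U^2\,dy\,dx=\iint_{A_U\times A_U}I(\om,\om')\,dP_0\,dP_0,
\]
where, with $\Delta=S_\om-S_{\om'}$,
\[
I(\om,\om')=\int\Psi_r(\Delta(x))\,\zeta_U(x)\,(q\rho)(x,\om)\,(q\rho)(x,\om')\,dx .
\]
Take $k=\lceil3/\ep\rceil$. There are three kinds of pairs $(\om,\om')$.

(i) Suppose that $|\Delta'(x_U)|>r^{1/2-\ep}$. Since $\Delta''$ is bounded, $|\Delta'|\ge\frac12r^{1/2-\ep}$ on $3U$. Write
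\[
\Psi_r(\Delta)=r^{-1}\int\hat\Psi(\xi)\,e^{2\pi i\xi\Delta/r}\,d\xi,
\]
where only $1/2\le|\xi|\le2$ contributes, and substitute $x=x_U+r^{1/2}t$. In the variable $t$, the first derivative of the phase has modulus at least $cr^{-\ep}$. Its higher derivatives are bounded, and so is the $C^k$ norm of the amplitude. Integrating by parts $k$ times gives $|I|\le Cr^{-1/2+k\ep}\le Cr^2$.

(ii) Suppose that $|\Delta'(x_U)|\le r^{1/2-\ep}$ and $|\Delta(x_U)|>r^{1-2\ep}$. Then $|\Delta|\ge\frac12r^{1-2\ep}$ on $3U$. Since $\Psi$ is a Schwartz function, $|I|\le Cr^2$.

(iii) For the remaining pairs we use $|I|\le C|U|r^{-1}$. By \eqref{tang} at the point $x_U$, and since $P_0\le CP_{x_U}$, these pairs have measure at most $Cr^{\beta+3\eta/2}$.

Summing over $U$, we obtain
\[
\|u_r\|_2^2\le Cr^{\beta+3\eta/2-1}+Cr^{3/2}\le r^{\beta+\eta-1}
\]
for small $r$.
\end{proof}

\begin{proposition}\label{boot}
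Property $(\mathrm D_\beta)$ holds for every $\beta<\beta_0$.
\end{proposition}

\begin{proof}
It suffices to show that, for $0\le\beta<\beta_0$, property $(\mathrm D_\beta)$ implies $(\mathrm D_{\beta'})$ whenever $\beta'<\min\{1,\beta+\eta(\beta)\}$. Indeed, $\eta$ is bounded away from zero on compact subsets of $[0,\beta_0)$, so any $\beta<\beta_0$ is reached from $0$ in finitely many steps.

Choose $\ep>0$ such that $\beta'':=\min\{1-\ep,\beta+\eta(\beta)\}>\beta'$. Let $r_1=2^{j_1}r\in[r^\ep,2r^\ep)$. Then
\[
\kappa_r*\mu=\kappa_{r_1}*\mu+\sum_{0\le j<j_1}\psi_{2^jr}*\mu,\qquad\|\kappa_{r_1}*\mu\|_2^2\le Cr^{-\ep}.
\]
By Proposition \ref{smooth} with $q=1$, we can write $\kappa_r*\mu=u+v$, where
\[
\|u\|_2^2\le C(\log r)^2\,r^{\beta''-1},\qquad\|v\|_1\le Cr^{c\ep}.
\]

Take a Schwartz function $\vartheta\ge0$ with $\vartheta\ge1$ on $[-2,2]$ and $\hat\vartheta$ supported in $[-1,1]$. Then $\vartheta_r=\vartheta_r*\kappa_r$, and so
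\[
H:=\vartheta_r*\mu=\vartheta_r*u+\vartheta_r*v .
\]
Put $t=r^{\beta'-1}$. If $m_x[y-r,y+r]>r^{\beta'}$, then $H(x,y')>t$ for all $|y'-y|\le r$. By Fubini's theorem, the $\mu$-measure of the set of such $(x,y)$ is at most $\int_{\{H>t\}}H$. On $\{H>t\}$ we have
\[
H\le2|\vartheta_r*v|+4t^{-1}(\vartheta_r*u)^2 .
\]
So this measure is at most $Cr^{c\ep}+C(\log r)^2r^{\beta''-\beta'}$, which proves $(\mathrm D_{\beta'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{boot} and the Borel--Cantelli lemma along $r=2^{-j}$, the lower local dimension of $m_x$ at $y$ is at least $\beta_0$ for $\mu$-almost every $(x,y)$.

The upper local dimension is at most $1$ almost everywhere, as for any measure on the line. It is also at most $\chi_u/\chi_s$. Indeed, for $\PP$-almost every $(x,\om)$ and $w=\om|n$, the interval $G_w(x,J)$ contains $S_\om(x)$, has length $e^{-\chi_sn+o(n)}$, and has $m_x$-measure at least $\tau'_w(x)=e^{-\chi_un+o(n)}$.

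Finally, the $S_\om$ are uniformly Lipschitz and $\rho\asymp1$, so
\[
c\,r\,m_x[y-cr,y+cr]\le\mu\big(B((x,y),r)\big)\le Cr\,m_x[y-Cr,y+Cr].
\]
The theorem follows.
\end{proof}

\begin{proposition}\label{ac}
If $\chi_u>\chi_s$, then $\mu$ is absolutely continuous. Moreover, there are $k\ge1$ and $C,\delta_1>0$ such that
\begin{equation}\label{avg}
\int_0^1\|m_x^q-\kappa_r*m_x^q\|\,dx\le C|q|_k\,r^{\delta_1}\qquad(0<r<1).
\end{equation}
\end{proposition}

\begin{proof}
Now $\beta_0=1$ and $\eta(\beta)\ge\eta(1)>0$. Choose $\beta<1$ with $\beta+\eta(\beta)>1$, and apply Propositions \ref{boot} and \ref{smooth}. We may assume $|q|_k\le1$. The part of $\psi_r*\mu^q$ at distance more than $1$ from $J$ has $L^1$ norm $O(r)$. Hence, for some $\delta_1>0$,
\[
\|\psi_r*\mu^q\|_1\le C\|u_r\|_2+\|v_r\|_1+Cr\le Cr^{\delta_1}.
\]
The series
\[
\mu^q=\kappa_r*\mu^q+\sum_{j\ge1}\psi_{2^{-j}r}*\mu^q
\]
holds in the sense of distributions and therefore converges in $L^1$. This gives absolute continuity and \eqref{avg}.
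\end{proof}

Together with Theorem \ref{B}, this already proves Corollary \ref{main}.

\section{Regularity on Every Leaf}\label{s.every}

By \eqref{selfm}, any given leaf measure is made of rescaled copies of the measures on many well distributed leaves. We use \eqref{holo} to replace each of these leaves by a nearby one on which \eqref{avg} gives information.

\begin{proof}[Proof of Theorem \ref{A}]
Fix $x\in[0,1]$ and a small $r$. Put $\varrho=r^\ep$, where $\ep\le1/4$ is chosen below, and $\lambda_w=\max_y|\partial_yG_w(x,y)|$. Let $\mathcal W$ be the set of words with $\lambda_w\le r\varrho^{-2}$ that have no proper prefix with this property. Their cylinders partition $\Sigma$.

By (H2) and Lemma \ref{basic}(1), every $w\in\mathcal W$ satisfies
\[
\lambda_w\asymp r\varrho^{-2},\qquad c\log(1/r)\le|w|\le C\log(1/r),
\]
with constants independent of $\ep$ and $x$. Since $|I_w|\le\theta^{|w|}$, we can fix $\ep$ so small that $|I_w|\le\varrho^3$ for all $w\in\mathcal W$.

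Let $e(x')=\|m_{x'}-\kappa_\varrho*m_{x'}\|$. Choose $x_w\in I_w$ with $|I_w|\,e(x_w)\le\int_{I_w}e$. Intervals $I_w$ whose words have the same length do not overlap, and $\tau'_w(x)\asymp|I_w|$. So \eqref{avg} gives
\begin{equation}\label{sume}
\sum_{w\in\mathcal W}\tau_w'(x)\,e(x_w)\le C\log(1/r)\,\varrho^{\delta_1}.
\end{equation}

Fix $\zeta\in C_c^\infty(\operatorname{int}J)$ equal to $1$ on $g(M)$, which contains the supports of all leaf measures. Write
\[
m_{\tau_wx}=(m_{\tau_wx}-m_{x_w})+\zeta\,(m_{x_w}-\kappa_\varrho*m_{x_w})+\zeta\,(\kappa_\varrho*m_{x_w}).
\]
We push each term forward by $G=G_w(x,\cdot)$, convolve with $\psi_r$, and estimate the $L^1$ norm.

For the first term, if $|\varphi|\le1$ then
\[
\|(\psi_r*\varphi)\circ G\|_{C^1}\le C(1+\lambda_w/r)\le C\varrho^{-2}.
\]
By duality and \eqref{holo}, this term contributes at most $C\varrho^{-2}|I_w|\le C\varrho$.

The second term contributes at most $Ce(x_w)$.

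The third term is a function $\phi$ with compact support in $\operatorname{int}J$ and $\|\phi\|_1+\|\phi'\|_1\le C/\varrho$. Its image has density $(\phi/|G'|)\circ G^{-1}$. By Lemma \ref{basic}(1), the derivative of this density has $L^1$ norm at most $C/(\varrho\lambda_w)$. Since $\int\psi=0$, the contribution is at most $Cr/(\varrho\lambda_w)\le C\varrho$.

Adding these bounds by means of \eqref{selfm} and \eqref{sume}, we find $\delta_2\in(0,1)$ such that
\[
\|\psi_r*m_x\|_{L^1(\R)}\le Cr^{\delta_2}\qquad\text{for all $x$ and $0<r<1$}.
\]
Summing over dyadic scales, $m_x$ has a density $h_x$, and $\|h_x-\kappa_r*h_x\|_1\le Cr^{\delta_2}$.

We also have $\|\psi_r*m_x\|_\infty\le C/r$. Hence $\|\psi_r*m_x\|_p^p\le Cr^{\delta_2-(p-1)}$, and $\|h_x\|_p$ is bounded uniformly in $x$ for $1<p<1+\delta_2$.

Finally, \eqref{holo} gives $\|\kappa_r*(h_x-h_{x'})\|_1\le C|x-x'|/r$, while $\|(\kappa_r*h_x)'\|_1\le C/r$. Therefore
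\[
\|h_x(\cdot+t)-h_{x'}\|_1\le Cr^{\delta_2}+C(|t|+|x-x'|)/r .
\]
If $|t|+|x-x'|<1$, take $r=(|t|+|x-x'|)^{1/2}$. Otherwise the desired bound is trivial.
\end{proof}

\section{Exponential Decay of Correlations}\label{s.decay}

As in \cite{CN17}, we first prove convergence of the leaf averages. Estimate \eqref{avg} then upgrades it to convergence in total variation.

\begin{proof}[Proof of Theorem \ref{D}]
Let $k$ be as in Proposition \ref{ac}. Suppose first that $\phi$ is smooth and $\int\phi\,d\mu=0$. Put
\[
q_n(x,\om)=\phi\big(x_n,S_{\sigma^n\om}(x_n)\big).
\]
On $X$ this equals $\phi\circ\Pi\circ R^n$. Since $T^n\circ\Pi\circ R^n=\Pi$, we get $T^n_*(\phi\mu)=\mu^{q_n}$. By Lemma \ref{basic}, $|q_n|_k\le C\|\phi\|_{C^k}$ uniformly in $n$.

The leaf average $\bar\phi(x)=\int\phi(x,y)\,dm_x(y)$ has zero integral. By \eqref{holo}, $\|\bar\phi\|_{\rm Lip}\le C\|\phi\|_{C^1}$. Let $j=\lfloor n/2\rfloor$. By \eqref{markov}, the $P_x$-conditional expectation of $q_n(x,\cdot)$ given $\om|j$ is $\mathcal L^{n-j}\bar\phi(x_j)$. By \eqref{cone}, it is $O(e^{-cn}\|\phi\|_{C^1})$.

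For $\varphi\in C^1(J)$, the function $\om\mapsto\varphi(S_\om(x))$ is within $C\theta^j\|\varphi\|_{C^1}$ of $\varphi(G_{\om|j}(x,y_0))$, where $y_0\in J$ is fixed. The latter depends only on $\om|j$. Hence
\[
|m_x^{q_n}(\varphi)|\le Ce^{-cn}\|\varphi\|_{C^1}\|\phi\|_{C^1}.
\]
By duality, $\|\kappa_r*m_x^{q_n}\|_1\le Cr^{-1}e^{-cn}\|\phi\|_{C^1}$. Combining this with \eqref{avg},
\[
\|T^n_*(\phi\mu)\|\le C\|\phi\|_{C^k}\big(r^{\delta_1}+r^{-1}e^{-cn}\big).
\]
The choice $r=e^{-cn/2}$ gives $c_1>0$ such that every smooth $\phi$ satisfies
\[
\|T_*^n(\phi\mu)-\mu(\phi)\mu\|\le Ce^{-c_1n}\|\phi\|_{C^k}.
\]

A function $\phi\in C^\alpha(M)$ is uniformly within $Ct^\alpha\|\phi\|_{C^\alpha}$ of a smooth function whose $C^k$ norm is at most $Ct^{-k}\|\phi\|_{C^\alpha}$. Taking $t=e^{-c_1n/(2k)}$ completes the proof.
\end{proof}

\end{document}
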